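\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GG}{\mathbb G}
\newcommand{\one}{\mathbf 1}
\newcommand{\Hi}{\mathcal H}
\newcommand{\Th}{\mathcal T}
\newcommand{\Vel}{\mathcal V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Three quasi-particles: asymptotic completeness without spectral assumptions on the subsystems}
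\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove asymptotic completeness for three quasi-particles under explicit conditions on the dispersion relations and the pair potentials. For convex dispersion relations in $\R^3$, such as the relativistic one, the channels exhaust the absolutely continuous subspace for all potentials that are $O(\la x\ra^{-\mu})$ with $\mu>1$. They exhaust all scattering states if $\mu>6/5$ or if the system is rotation invariant. We also treat non-convex dispersion relations, including lattice systems with finite-range interactions.
\end{abstract}
\tableofcontents

\section{Introduction}
This note concerns the large-time behavior of solutions of
\begin{equation}\label{SE}
i\partial_t\psi=H\psi,\qquad H=H_0+\sum_aV_a(x^a),\qquad H_0=\sum_{j=1}^3\omega_j(p_j),\qquad \psi(0)\in L^2(\GG^3).
\end{equation}
The notation is as follows.
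\begin{itemize}
\item $\GG$ is $\R^d$ or $\Z^d$, with $d\ge2$. Particle $j$ has position $x_j\in\GG$ and quasi-momentum $p_j$, which lies in $\R^d$ or in the torus, respectively.
\item $\omega_j$ is its dispersion relation and $v_j=\nabla\omega_j$ is its group velocity.
\item $a=(jl)$ runs over the three pairs, $x^a=x_j-x_l$, and $v^a=v_j(p_j)-v_l(p_l)$.
\item $V_a$ is a real function, and $H_a=H_0+V_a(x^a)$.
\end{itemize}
Typical examples are $\omega_j=\sqrt{p^2+m_j^2}$ and $\omega_j=|p|^4$ on $\R^d$, and the magnon dispersion relation $\omega_j=J_j\sum_n(1-\cos p^{(n)})$ on the lattice.

For quadratic $\omega_j$ and short-range potentials, asymptotic completeness (AC) was proved by Enss \cite{E83} for three particles and by Sigal and Soffer \cite{SS} for any number; see also \cite{Graf}. These proofs use the separation of the motion of a cluster from its internal motion, which fails for other $\omega_j$. Mourre estimates for classes of dispersive systems are due to Derezi\'nski \cite{Der}, G\'erard \cite{Ger} and Damak \cite{Dam}. Zielinski \cite{Zie} treated dispersive charge transfer models. Breeling and Soffer \cite{BS} proved AC at negative energies for a three-body model with a massless particle.

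The closest earlier result is that of Soffer and Wu \cite{SW}. They obtain AC for \eqref{SE} in $\R^3$ when $V_a=O(\la x\ra^{-5})$, under a list of assumptions on the two-body subsystems. The list includes the absence of threshold eigenvalues and resonances at every pair momentum, a restriction on embedded eigenvalues, regularity and localization of the eigenprojections, and pointwise local decay estimates. For convex dispersion relations we remove all of these assumptions and lower the exponent $5$ to any $\mu>6/5$. We reach the whole short-range class $\mu>1$ for rotation invariant systems, and for all convex systems as far as the absolutely continuous subspace is concerned.

\subsection{Problems}
The total momentum $K=p_1+p_2+p_3$ is conserved, so $H=\int^\oplus H(K)\,dK$. Let $\Hi_c$ and $\Hi_{ac}$ be the direct integrals of the continuous and of the absolutely continuous subspaces of the fibers $H(K)$. By Ruelle's theorem, $\Hi_c$ is the space of scattering states; see \cite[Section 2]{SW}.

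We write formulas for the pair $a=(12)$; the others follow by permutation. In the fiber we use the coordinates $x=(x^a,y)$, where $y=x_2-x_3$. The conjugate momenta are $p=(q,k)$, where $q=p_1$ and $k=p_1+p_2$. Then
\[
H_a(K)=\int^\oplus\big(h(k)+\omega_3(K-k)\big)dk,\qquad h(k)=h_0(k)+V_a,\qquad h_0(k)=\omega_1(q)+\omega_2(k-q).
\]
Let $P_a$ be the direct integral of the projections onto the pure point subspaces of the $h(k)$. The channel wave operators are
\[
\Omega_0=\operatorname*{s-lim}_{t\to\infty}e^{itH}e^{-itH_0},\qquad \Omega_a=\operatorname*{s-lim}_{t\to\infty}e^{itH}e^{-itH_a}P_a .
\]
We say that AC holds if they exist and
\begin{equation}\label{AC}
\Ran\Omega_0\oplus\bigoplus_a\Ran\Omega_a=\Hi_c .
\end{equation}
Every scattering state then satisfies $\|\psi(t)-e^{-itH_0}\psi_0-\sum_ae^{-itH_a}\psi_a\|\to0$ for suitable $\psi_0$ and $\psi_a=P_a\psi_a$. All statements and proofs apply equally to $t\to-\infty$.

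\subsection{Preliminaries, assumptions and results}
\begin{assumption}\label{A1}
Each $\omega_j$ is smooth and, after adding a constant, $\omega_j\ge1$. If $\GG=\R^d$, then $\omega_j\ge c\la p\ra^{n_j}$ and $|\partial^\alpha\omega_j|\le C_\alpha\la p\ra^{n_j}$ for some $n_j>0$ and all $\alpha$.
\end{assumption}
We call the system \emph{convex} if $\GG=\R^d$ and each Hessian $\nabla^2\omega_j$ is positive definite outside a finite set. We call it \emph{analytic} if each $\omega_j$ is real analytic.

\begin{assumption}\label{A2}
\textup{(a)} For each $j$, momentum space is a countable union of sets on each of which $|v_j(p)-v_j(p')|\ge c|p-p'|$, with $c>0$ depending on the set.

\textup{(b)} For $j\ne l$ and each compact $\mathcal K\subset\{v_j(p_j)\ne v_l(p_l)\}$ there are $C,\gamma>0$ with the following property. For all $k$ and $e$, all lines $\ell\subset\R^d$ and all $\theta>0$, the set
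\[
\{q:\ (q,k-q)\in\mathcal K,\ \ \omega_j(q)+\omega_l(k-q)=e,\ \ \dist(v_j(q),\ell)\le\theta\}
\]
has $(d-1)$-dimensional measure at most $C\theta^\gamma$.
\end{assumption}
Part (b) says that the possible outgoing velocities of a collision do not concentrate on a line. The next lemma covers all three examples above when $d\ge3$ and $m_j,J_j>0$, and the first two also when $d=2$.

\begin{lemma}\label{L:ex}
Assumption \ref{A2} holds in each of the following cases:
\begin{enumerate}
\item $d\ge3$ and the Hessians are everywhere invertible;
\item $d\ge3$, the system is analytic, and each $v_j$ takes every value at most countably often;
\item $d=2$ and the system is convex and analytic.
\end{enumerate}
\end{lemma}
\begin{proof}
In case 1, $v_j$ is a local diffeomorphism. This gives (a). The set in (b) is covered by $C/\theta$ balls of radius $\theta$, so $\gamma=d-2$ works.

In the other cases, stratify momentum space into analytic manifolds on which $v_j$ has constant rank. Its fibers are countable, so it is an immersion on each stratum. This gives (a). The analytic function $\dist(v_j,\ell)^2$ does not vanish on any open piece of a regular energy surface. For $d\ge3$ this follows from (a). In case 3 the surface is a closed analytic curve, which the injective map $v_j$ cannot send into a line. The relevant $(k,e,\ell)$ form a compact set. Hence, in finitely many charts, some directional derivative of bounded order of this function is bounded away from zero. The one-dimensional sublevel set estimate gives (b).
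\end{proof}

\begin{assumption}\label{A3}
$|V_a(x)|\le C\la x\ra^{-\mu}$ for some $\mu>1$, and at least one of the following holds:
\begin{itemize}
\item[\textup{(a)}] the system is convex;
\item[\textup{(b)}] outside a bounded set, each $V_a$ agrees with a smooth function on $\R^d$ that satisfies $|\partial^\alpha V_a|\le C_\alpha\la x\ra^{-\mu-|\alpha|}$;
\item[\textup{(c)}] $\gamma$ can be chosen independently of $\mathcal K$, and $\mu>\max\{2,\frac12+\frac{d-1}\gamma\}$.
\end{itemize}
\end{assumption}
Assumptions \ref{A1}--\ref{A3} are in force throughout. We now define thresholds. They are the energies at which a pair can stay together and move, on average, with the velocity of the third particle.

\begin{definition}
Let $\Vel_a(k,e)\subset\R^d$ be the closed convex hull of the following vectors:
\begin{itemize}
\item $v_2(k-q)$, where $q$ is a critical point of $h_0(k)$ with critical value $e$;
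\item $v(u):=\la u,v_2(k-q)u\ra$, where $h(k)u=eu$ and $\|u\|=1$.
\end{itemize}
The \emph{threshold set} $\Th(K)$ is the union over the three pairs of the sets
\[
\{e+\omega_3(K-k):\ v_3(K-k)\in\Vel_a(k,e)\}.
\]
The subset $\Th_0(K)$ is defined in the same way, using critical points only.
\end{definition}
The set $\Th_0(K)$ depends only on the $\omega_j$. We show in Section \ref{S:thr} that it is countable for convex systems and for analytic systems.

\begin{theorem}\label{Thm}
Under Assumptions \ref{A1}--\ref{A3}, AC holds in each of the following cases.
\begin{itemize}
\item[\textup{(i)}] The system is convex and the negative parts $(V_a)_-$ lie in $L^{1+d/2}$. The latter is automatic if $d=2$, or if $d=3$ and $\mu>6/5$.
\item[\textup{(ii)}] $\GG=\R^d$, the system is convex or analytic, and all $\omega_j$ and $V_a$ are radial.
\item[\textup{(iii)}] $\GG=\Z^d$, the system is analytic, and the $V_a$ have finite support.
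\item[\textup{(iv)}] $\Th_0(K)$ is countable for almost every $K$ and, for each pair and all but countably many $k$, no critical value of $h_0(k)$ is an eigenvalue of $h(k)$.
\end{itemize}
Moreover, for every convex system in $\R^3$ and every $\mu>1$, the wave operators exist and \eqref{AC} holds with $\Hi_{ac}$ in place of $\Hi_c$.
\end{theorem}

\begin{remark}
Outside case (iv), nothing is assumed about the spectra of the subsystems. Threshold resonances, threshold eigenvalues, embedded eigenvalues and infinitely many bound states are all allowed. The Coulomb tail shows that $\mu>1$ cannot be weakened to $\mu\ge1$. Case (iii) includes three particles with Hubbard interactions on $\Z^d$, $d\ge3$.
\end{remark}
\begin{remark}
For convex systems in $\R^3$ with $1<\mu\le6/5$, we do not exclude singular continuous spectrum outside cases (i), (ii) and (iv). We do not treat $d=1$, massless particles, or more than three particles. Our conditions on $\omega_j$ also differ from those of \cite{SW}, where $W^{4,\infty}_{loc}$ regularity is combined with assumed dispersive estimates.
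\end{remark}

The theorem follows from three propositions. The first two hold for every $K$ and every $E\notin\Th(K)$, with a sufficiently small open interval $\Delta\ni E$.

\begin{proposition}\label{P:ex}
In the fiber $K$, the limits $\Omega_0\one_\Delta(H_0)$ and $\Omega_a\one_\Delta(H_a)$ exist.
\end{proposition}
\begin{proposition}\label{P:comp}
Let $\Pi$ be the projection onto the orthogonal complement of their ranges in $\Ran\one_\Delta(H(K))$. Then $\Ran\Pi$ is spanned by eigenvectors of $H(K)$.
\end{proposition}
\begin{proposition}\label{P:thr}
In cases \textup{(i)--(iv)}, $\Th(K)$ is countable for almost every $K$. For every convex system in $\R^3$, it has Lebesgue measure zero for almost every $K$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Thm}]
For almost every $K$ the set $\Th(K)$ is null, and $H_0(K)$ and $H_a(K)$ are absolutely continuous by Lemma \ref{L:two} below. By Proposition \ref{P:ex} the wave operators exist in these fibers, and hence on the full space by dominated convergence. Their ranges lie in $\Hi_{ac}$. The ranges are mutually orthogonal: $e^{-itH_a}P_a\phi$ stays localized in $x^a$ and leaves every bounded region of the fiber, while a free wave leaves every region where some $x^a$ is bounded. By Proposition \ref{P:comp}, the spectral measure of a continuous vector orthogonal to these ranges is carried by $\Th(K)$. It is therefore singular, and it vanishes if $\Th(K)$ is countable.
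\end{proof}

The proof of Proposition \ref{P:comp} follows the incoming/outgoing scheme of Enss \cite{E78,E83}. The obstacle is that a collision can send a particle towards the third one, and we have no monotone quantity that limits how often this happens. We use diffraction instead. At distance $T$ from the third particle, a pair emits fast particles only from a region of size $T^\rho$, with $\rho$ small. By the uncertainty principle, so small a source cannot aim at the third particle. This plays the role of the compactness of the iterated kernel in Faddeev's method. It needs no information about $h(k)$ at thresholds or at embedded eigenvalues.

\section{Basic dynamics}
From now on we work in a fiber and drop $K$ from the notation, so that $H_0=\omega(p)$. Cutoff functions are real and smooth. A tilde denotes a cutoff of the same kind that equals $1$ near the support of the original one. For quantities that depend on a large parameter $T$ (or $R$), we write $X\approx Y$ if $\|X-Y\|\le CT^{-\kappa}$ for some $\kappa>0$. The constants are uniform over vectors of bounded norm.

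\subsection{Propagation bounds}
We often use non-stationary phase in the following form. Let $\eta_0<1/2$, and let $\beta(p)$ be supported in a fixed compact set, with $|\partial^\alpha\beta|\le C_\alpha T^{\eta_0|\alpha|}$. Then the kernel of $e^{-itH_0}\beta(p)$ is $O(D^{-\infty})$ wherever
\begin{equation}\label{NS}
D:=\dist\big(x-x',\,t\nabla\omega(\supp\beta)\big)\ge c(T+|t|)^{1-\eta_0}.
\end{equation}
An operator is \emph{quasi-local} if its blocks between unit cubes at distance $D$ have norm $O(\la D\ra^{-\infty})$.

\begin{lemma}\label{L:loc}
Let $H',H''$ be among $H,H_a,H_0$, and let $f\in C_c^\infty(I)$, where $I$ is a bounded interval.
\begin{itemize}
\item[\textup{(a)}] $f(H')$ and $\nabla\omega(p)f(H')$ are quasi-local.
\item[\textup{(b)}] \textup{(Finite speed.)} There is $c_*=c_*(I)\ge1$ such that $\|\one_Xe^{-itH'}f(H')\one_Y\|=O(D^{-\infty})$ whenever $\dist(X,Y)\ge D\ge c_*|t|$.
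\item[\textup{(c)}] If $|x^b|\ge D$ on $Y$ for every potential $V_b$ that occurs in $H'-H''$, then $\|(f(H')-f(H''))\one_Y\|\le C/D$.
\end{itemize}
\end{lemma}
\begin{proof}
Conjugation by $e^{i\xi\cdot x}$ translates $\omega$ and fixes the potentials. By Assumption \ref{A1}, all iterated commutators of $x$ with $H_0(H'-z)^{-1}$ are therefore bounded, by powers of $|\operatorname{Im}z|^{-1}$ for bounded $z$. So this operator is quasi-local with such constants. The Helffer--Sj\"ostrand formula gives (a) and, with the resolvent identity, (c).

For (b), replace $H'$ in the exponent by $G=g(H')$, where $g\in C_c^\infty$ and $g(\lambda)=\lambda$ on $I$. Delete the blocks of $G$ at distance greater than $D^{1/2}$, at a cost $O(D^{-\infty})$. By Schur's test, conjugation with $\exp(D^{-1/2}\dist(x,Y))$ changes the truncated operator by $O(D^{-1/2})$. Gronwall's inequality gives the bound $C\exp(D^{-1/2}(C|t|-D/2))$ for propagation over a distance $D/2$. Together with (a), this proves (b).
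\end{proof}

Fix a pair $a$. A multiplier $Q(p)$ is \emph{fast} if $Q\in C_c^\infty(\{v^a\ne0\})$. Put $W_r=r^{-1/2}\la x^a/r\ra^{-\mu/2}$. For fast $Q$, uniformly in $r\ge1$,
\begin{equation}\label{smooth}
\|W_re^{-itH_0}Q\phi\|_{L^2_t}\le C\|\phi\|,\qquad
\Big\|W_r\int_0^te^{-i(t-s)H_0}QF(s)\,ds\Big\|_{L^2_t}\le C\|W_r^{-1}F\|_{L^2_t}.
\end{equation}
These follow by Plancherel's theorem from the Agmon--H\"ormander bound $\sup_{z\notin\R}\|W_rQ(H_0-z)^{-1}W_r\|\le C$; see \cite[\S14.2]{Hor}. To recall its proof, localize $Q$ so that one component of $v^a$ does not vanish, and freeze the other momenta. In the remaining position variable the kernel of $Q(H_0-z)^{-1}$ is bounded, and $W_r$ is dominated by a function of bounded $L^2$ norm.

\subsection{The two-body subsystems}
Call a set \emph{thin} if it has $\sigma$-finite $d$-dimensional Hausdorff measure. By Eilenberg's inequality \cite[2.10.25]{Fed}, almost every fiber of a Lipschitz map from a thin set to $\R^d$ is countable.

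\begin{lemma}\label{L:two}
\textup{(a)} For every $K$, $H_0$ is absolutely continuous and $\Omega_0$ exists. If $P_a\phi=0$, then $\|e^{-itH_a}\phi-e^{-itH_0}\phi_+\|\to0$ for some $\phi_+$.

\textup{(b)} For almost every $K$, $H_a(K)$ is absolutely continuous.
\end{lemma}
\begin{proof}
(a) By Assumption \ref{A2}(a), the set $\{(p_1,p_2):v_1(p_1)=v_2(p_2)\}$ is thin. So $h_0(k)$ has countably many critical points for almost every $k$. In particular $v^a\ne0$ almost everywhere, which gives absolute continuity and, by Cook's method, the existence of $\Omega_0$. When the critical values of $h_0(k)$ form a countable closed set, the wave operators for $(h(k),h_0(k))$ exist and their range is the continuous subspace of $h(k)$. This is the Enss--Simon theorem \cite{E78,Sim}; its proof uses only non-stationary phase and is the same on the lattice. Integration over $k$ gives the last claim.

(b) Work on the full space. Let $\phi$ be a state of the pair with $\sup_k\|\phi(k)\|<\infty$. Let $\phi_3$ be a state of particle 3 with $\hat\phi_3\in C_c^\infty(\{\det\nabla^2\omega_3\ne0\})$. By Sard's theorem and Assumption \ref{A2}(a), this open set has full measure, so the vectors $\phi\otimes\phi_3$ are total. The joint spectral measure of $(K,H_a)$ in such a vector has Fourier transform
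\[
\la\phi,e^{i(z\cdot k-th(k))}\phi\ra\,\la\phi_3,e^{i(z\cdot p_3-t\omega_3)}\phi_3\ra .
\]
The first factor is bounded in $L^2_z$, uniformly in $t$. The second is $O(\la t\ra^{-d/2})$. Since $d\ge2$, the measure has an $L^2$ density. Disintegrate in $K$ and use a countable total set.
\end{proof}

We need a Mourre estimate only for $H_a$, and only locally in $k$.

\begin{lemma}\label{L:M}
Let $E\notin\Th(K)$. There is a bounded open interval $\Delta\ni E$, with $\nabla\omega\ne0$ on $\omega^{-1}(\overline\Delta)$, such that the following holds for each $a$. The set of $k$ for which the fiber of $H_a$ has spectrum in $\overline\Delta$ is covered by finitely many open sets $O$. For each $O$ there are $\xi\in\R^d$ and a vector field $w\in C_c^\infty$ such that
\[
A=\xi\cdot y+\tfrac12\big(w(q)\cdot x^a+x^a\cdot w(q)\big)
\]
satisfies $\Xi\,i[H_a,A]\,\Xi\ge\Xi^2$ for all $\Xi=f(H_a)\chi(k)$ with $f\in C_c^\infty(\Delta)$ and $\chi\in C_c^\infty(O)$.
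\end{lemma}
\begin{proof}
Critical values of $\omega$ belong to $\Th(K)$. By compactness it suffices to work near one $k_0$. Put $e_0=E-\omega_3(K-k_0)$. Choose $\xi$ with $\xi\cdot(v-v_3(K-k_0))\ge3$ for all $v\in\Vel_a(k_0,e_0)$. Take $w$ equal to a large multiple of $v^a(q,k_0)$ near the surface $\{h_0(k_0)=e_0\}$. Then
\[
B_0:=\xi\cdot(v_2-v_3)+w\cdot v^a\ge2
\]
near that surface. The fiber of $i[H_a,A]$ is $B(k)=B_0+i[V_a,A]$. The last term is compact, because $|x^a|V_a\to0$.

If the estimate failed, there would be $k_n\to k_0$ and unit vectors $u_n\rightharpoonup u$ with $(h(k_n)-e_0)u_n\to0$ and $\la u_n,B(k_n)u_n\ra<1$. Up to $o(1)$, we may replace $k_n$ by $k_0$. Then $h(k_0)u=e_0u$. The virial theorem for $A-\xi\cdot y$ gives $\la u,Bu\ra=\la u,\xi\cdot(v_2-v_3)u\ra\ge3\|u\|^2$. For $u_n'=u_n-u$, compactness gives $(h_0(k_0)-e_0)u_n'\to0$, and so $\la u_n',Bu_n'\ra\ge2\|u_n'\|^2-o(1)$. The cross terms tend to zero. Hence $\liminf\la u_n,Bu_n\ra\ge2$, a contradiction.
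\end{proof}

Part (a) of the next lemma is a low-regularity form of the minimal velocity estimate of \cite{HSS}.

\begin{lemma}\label{L:min}
Let $A$, $f$, $\chi$ be as in Lemma \ref{L:M}.
\begin{itemize}
\item[\textup{(a)}] Let $\Theta'=-\varphi^2$ with $\varphi\in C_c^\infty(\R)$. Let $\phi(t)=e^{-itH_a}f(H_a)\chi(k)u$ with $\|u\|\le1$. For some $\alpha>0$ and all $0\le t\le T$,
\[
\la\phi(t),\Theta((A-t)/T)\phi(t)\ra\le\la\phi(0),\Theta(A/T)\phi(0)\ra+CT^{-\alpha}.
\]
\item[\textup{(b)}] Let $\Theta'\in C_c^\infty(\R)$ and $\zeta\in C_c^\infty(\R^{2d})$. Suppose that $\xi\cdot y+w(q)\cdot x^a\le\lambda$ for $x\in\supp\zeta$ and all $q$, and that $\supp\Theta\subset(\lambda,\infty)$. Then $\|\Theta(A/T)\zeta(x/T)\|\le CT^{-1/2}$. The same holds with $A$ replaced by $-A$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The group $e^{isA}$ acts by a smooth flow in momentum space, so $s\mapsto e^{isA}H_0e^{-isA}H_0^{-1}$ is smooth in norm. For $m=0,1,2$, the part of $V_a$ supported in $\la x^a\ra\sim2^n$ has $m$-th commutator with $A$ of norm $O(2^{n(m-\mu)})$. So $s\mapsto e^{isA}V_ae^{-isA}$ is $C^{1+\alpha}$ in norm for $0<\alpha<\min(1,\mu-1)$. The same then holds for $G=g(H_a)$, with $g$ as in the proof of Lemma \ref{L:loc}. The Fourier representation of $\Theta$ gives
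\[
(\partial_t+i[G,\cdot\,])\,\Theta((A-t)/T)=-T^{-1}\varphi\,(i[G,A]-1)\,\varphi+O(T^{-1-\alpha}),
\]
where $\varphi=\varphi((A-t)/T)$. The operator $\tilde f(H_a)\tilde\chi(k)$ fixes $\phi(t)$ and commutes with $\varphi$ up to $O(1/T)$. Apply Lemma \ref{L:M} and integrate in $t$.

(b) Write $\zeta=\zeta(x/T)$, $\Theta=\Theta(A/T)$ and $X=(A/T-\lambda)\zeta$. The operators $\zeta$ and $X$ are bounded. Their commutators with $A/T$, and hence with $\Theta$, are $O(1/T)$. The sharp G\aa rding inequality gives $\zeta X\le C/T$. Therefore
\[
c\,\zeta\Theta^2\zeta\le\zeta\Theta^2X=\Theta\zeta X\Theta+O(1/T)\le C/T.\qedhere
\]
\end{proof}

\subsection{Thresholds and the Feynman--Hellmann formula}\label{S:thr}
Here we prove Proposition \ref{P:thr}. The later sections do not depend on this one. We use two observations.

First, suppose that $h(k_n)u_n=e_nu_n$, $\|u_n\|=1$ and $(k_n,e_n,u_n)\to(k,e,u)$ in norm. The identity $(e_n-e)\la u,u_n\ra=\la(h_0(k_n)-h_0(k))u,u_n\ra$ gives the Feynman--Hellmann formula
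\begin{equation}\label{FH}
e_n-e=v(u)\cdot(k_n-k)+o(|k_n-k|).
\end{equation}
Second, let $S$ be a thin set of pairs $(k,v)$. Then
\begin{equation}\label{count}
\{k:(k,v_3(K-k))\in S\}\ \text{ is countable for almost every }K.
\end{equation}
Indeed, on each set in Assumption \ref{A2}(a), $p_3$ is a Lipschitz function of $v_3(p_3)$. So $K=k+p_3$ is a Lipschitz function of $(k,v)$.

\begin{lemma}\label{L:noncrit}
The set of $(k,v)$ such that $v\in\Vel_a(k,e)$ for some non-critical value $e$ of $h_0(k)$ is thin.
\end{lemma}
\begin{proof}
Fix such $(k,e)$ and write $x$ for $x^a$. For $u\in L^2$ and $s\ge0$ we have Agmon's division estimate \cite{Ag},
\[
\|\la x\ra^sh_0u\|\le C_s\|\la x\ra^{s+1}(h_0-e)u\|.
\]
Away from the energy surface this is clear. Near the surface take $z_1=h_0-e$ as a coordinate. If $g\in H^{s+1}$ and $g/z_1\in L^2$, then $g$ has zero trace on $\{z_1=0\}$, and $g/z_1=\int_0^1(\partial_1g)(tz_1,z')\,dt$ is bounded in $H^s$.

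Since $\mu>1$, iteration shows that eigenvectors satisfy the first of the bounds
\begin{equation}\label{ag}
\|\la x\ra h_0u\|\le C\|u\|,\qquad\qquad\dist(u,\ker(h-e))\le C\|\la x\ra(h-e)u\|.
\end{equation}
The second holds for all $u$. It follows from the case $s=0$ by the usual compactness argument, because $\la x\ra V_ah_0^{-1}$ is compact.

Split the set of $(k,e)$ into countably many pieces, each with a uniform constant in \eqref{ag} and with small diameter. Let $(k,e)$ and $(k',e')$ lie in one piece, and put $\varrho=|k-k'|+|e-e'|$. Let $u'$ be a unit eigenvector at $(k',e')$, and let $u$ be its projection onto $\ker(h(k)-e)$. By \eqref{ag}, both $\la x\ra(h(k)-e)u'$ and $u'-u$ are $O(\varrho)$. Hence
\[
e'-e-v(u')\cdot(k'-k)=\la u'-u,(h(k)-e)u'\ra+O(\varrho^2)=O(\varrho^2).
\]
In particular $\varrho\le C|k-k'|$. Take convex combinations and exchange the two points. We obtain $|(v-v')\cdot(k-k')|\le C|k-k'|^2$ for $v\in\Vel_a(k,e)$ and $v'\in\Vel_a(k',e')$. As in Minty's parametrization of monotone sets, $(k,v)$ is then a Lipschitz function of $v+3Ck$.
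\end{proof}

Eigenvectors at a threshold need not decay, so they require another argument. It rests on a version of the cap covering of Ewald, Larman and Rogers \cite{ELR}; closely related statements appear in \cite{FPR}. Recall that $\xi$ is an \emph{$\epsilon$-subgradient} of $\Phi$ at $k$ if $\Phi(k')\ge\Phi(k)+\xi\cdot(k'-k)-\epsilon$ for all $k'$.

\begin{lemma}\label{L:cap}
Let $\Phi$ be convex and Lipschitz on $\R^d$, let $U$ be a ball, and let $0<\delta<1$. There are points $k_i$ and symmetric convex bodies $M_i\supset B(0,\delta)$, with $\sum|M_i|\le C$, that have the following property. If $\xi,\xi'$ are $\delta^2$-subgradients at $k\in U$, then for some $i$
\[
|k-k_i|\le C\delta,\qquad\xi-\xi'\in M_i,\qquad|(\xi-\xi')\cdot(k-k_i)|\le C\delta^2.
\]
The constant $C$ depends only on $U$ and on the Lipschitz constant.
\end{lemma}
\begin{proof}
Let $\Psi$ be the Legendre transform of $\Phi+|k|^2/2$. Then $\nabla\Psi$ is $1$-Lipschitz and $|\nabla\Psi(z)-z|\le C$. Put
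\[
D_z(w)=\Psi(z+w)-\Psi(z)-\nabla\Psi(z)\cdot w,\qquad M(z)=\{w:D_z(\pm w)\le\delta^2\}.
\]
These bodies are uniformly bounded and contain $B(0,\delta)$. Suppose that $l(z)=\Psi(z)-k\cdot z-c$ is nonnegative everywhere and that $l(z\pm w)\le\delta^2$. Then $D_z(w)+D_z(-w)\le2\delta^2$ and $|\nabla l|^2\le2l$. By convexity,
\begin{equation}\label{mac}
w\in2M(z),\qquad|\nabla\Psi(z)-k|\le2\delta,\qquad|(\nabla\Psi(z)-k)\cdot w|\le\delta^2.
\end{equation}
Apply this to $l=D_z(\cdot-z)$ at a point $z'\in z+\frac12M(z)$, with $w\in\frac12M(z)$. We get
\begin{equation}\label{mac2}
M(z)\subset4M(z'),\quad|\nabla\Psi(z')-\nabla\Psi(z)|\le2\delta,\quad|(\nabla\Psi(z')-\nabla\Psi(z))\cdot w|\le\delta^2.
\end{equation}
If $z'\in z+\frac18M(z)$, it follows that $z\in z'+\frac12M(z')$, so that also $M(z')\subset4M(z)$.

Choose a maximal disjoint family $z_i+\frac18M(z_i)$ with centers in a fixed large ball. Set $k_i=\nabla\Psi(z_i)$ and $M_i=64M(z_i)$. Disjointness gives $\sum|M_i|\le C$. Given $k,\xi,\xi'$, \eqref{mac} applies with $z=k+\frac12(\xi+\xi')$ and $w=\frac12(\xi-\xi')$. By maximality, $z+\frac18M(z)$ meets some $z_i+\frac18M(z_i)$ at a point $z'$. Then $M(z)\subset16M(z_i)$, and \eqref{mac2} for $(z,z')$ and for $(z_i,z')$ finishes the proof.
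\end{proof}

For a convex system, the only critical value of $h_0(k)$ is its minimum $\tau(k)$, which is attained at a single point $q_0(k)$. Outside a finite set of $k$ the minimum is non-degenerate. There $q_0$ and $\tau$ are smooth and $\nabla\tau=v_2(k-q_0)$.

\begin{lemma}\label{L:crit}
Let the system be convex, and let $U$ be a closed ball that avoids this finite set. Put $S=\{(k,v):k\in U,\ v\in\Vel_a(k,\tau(k))\}$. If $(V_a)_-\in L^{1+d/2}$, then $S$ is thin. If $d=3$, then for every $\mu>1$ the set
\begin{equation}\label{KE}
\{(k+p_3,\ \tau(k)+\omega_3(p_3)):(k,v_3(p_3))\in S\}
\end{equation}
has measure zero in $\R^4$.
\end{lemma}
\begin{proof}
After a translation of $q$, we have $h(k)-\tau(k)=m(k,q)+V_a$, where $m$ vanishes to second order at $q=0$. Let $m_*$ be $m$ at the center of $U$. Uniformly on $U$,
\[
cm_*\le m\le Cm_*,\qquad|\nabla_km|+|\nabla_k^2m|\le Cm_*,\qquad|\nabla_qm|^2\le C(m+m^2).
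\]
The virial theorem gives $\la u,v^au\ra=0$ for eigenvectors, so $v(u)-\nabla\tau=\la u,\nabla_km\,u\ra$. For large $L$ put
\[
V^L=V_a\one(|x|\le L),\qquad h^L(k)=m(k,q)+V^L,\qquad\Lambda=1+\int(V^L_-)^{1+d/2}.
\]

\emph{Step 1: a convex function.} Let $D$ be of finite rank, with $0\le D\le1$. For every $c>0$ we have the Lieb--Thirring inequality
\[
\tr D(cm_*+V^L)\ge-C_c\Lambda;
\]
see \cite{Dau}. We recall Rumin's proof \cite{Rum}. Let $\varrho$ be the density of $D$, and let $N(\lambda)=(2\pi)^{-d}|\{m_*<\lambda\}|$. Then $\tr Dm_*\ge\int\!\int_0^\infty(\sqrt\varrho-\sqrt{N(\lambda)})_+^2\,d\lambda\,dx$. Where $\varrho\ge4N(4V^L_-/c)$, the inner integral is at least $\varrho V^L_-/c$. Elsewhere $\varrho V^L_-\le C(V^L_-)^{1+d/2}$.

Consequently, if $\tr Dh^L(k)\le1$ for some $k\in U$, then $\tr Dm_*\le C_1\Lambda$. Consider all $D$ that satisfy the latter bound. For $C_2$ large, the functions
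\[
\Phi_D(k)=C_2|k|^2-\Lambda^{-1}\tr Dh^L(k)
\]
are convex on $U$ and have uniformly bounded gradients. Let $\Phi$ be the supremum of their tangent planes at points of $U$. It is convex and Lipschitz on $\R^d$, uniformly in $L$, and it equals $\sup_D\Phi_D$ on $U$.

\emph{Step 2: a quasi-mode.} Let $(m+V_a)u=0$ and $\|u\|=1$. Let $\zeta$ equal $1$ on $B(0,\frac12)$ and be supported in $B(0,1)$. Put $\zeta_L=\zeta(x/L)$. The equation gives
\[
\|m(1-\zeta_L)u\|\le\|(1-\zeta_L)V_au\|+\|[m,\zeta_L]u\|\le C/L,
\]
and therefore $\|\nabla_qm\,(1-\zeta_{L/4})u\|\le CL^{-1/2}$. For $\varphi=\zeta_Lu$ we have
\[
h^L\varphi=[m,\zeta_L]u=-i\nabla\zeta_L\cdot\nabla_qm\,(1-\zeta_{L/4})u+O(L^{-2}).
\]
Thus, uniformly in $u$ and $k$,
\[
\|h^L\varphi\|\le CL^{-3/2},\qquad\la\varphi,\nabla_km\,\varphi\ra=v(u)-\nabla\tau+O(1/L).
\]

\emph{Step 3: subgradients.} Choose $D$ that minimizes $\tr Dh^L(k)$ up to $L^{-3/2}$. Put $\pi=|\varphi\ra\la\varphi|$, $D_0=(1-\pi)D(1-\pi)$ and $D_1=D_0+\pi$. Both $D_0$ and $D_1$ lie between $0$ and $1$, and both minimize up to $CL^{-3/2}$. So $\nabla\Phi_{D_0}(k)$ and $\nabla\Phi_{D_1}(k)$ are $\delta^2$-subgradients of $\Phi$ at $k$, where $\delta^2=CL^{-3/2}/\Lambda$. Their difference is $\Lambda^{-1}\la\varphi,\nabla_km\,\varphi\ra$. Differences of $\delta^2$-subgradients at $k$ form a compact convex set containing $0$. Hence every $(k,v)\in S$ satisfies $n:=v-\nabla\tau(k)=\Lambda(\xi-\xi')+O(1/L)$ with such subgradients $\xi,\xi'$. Since $1/L\le\Lambda\delta$, Lemma \ref{L:cap} gives an index $i$ with
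\begin{equation}\label{cell}
|k-k_i|\le C\delta,\qquad v\in\nabla\tau(k_i)+C\Lambda M_i,\qquad|n\cdot(k-k_i)|\le CL^{-3/2}.
\end{equation}

\emph{Step 4: counting.} The body $M_i$ is covered by $C|M_i|\delta^{-d}$ balls of radius $\delta$. If $\Lambda$ stays bounded, then $S$ is covered by $C\delta^{-d}$ balls of radius $\delta$, and $\delta\to0$ as $L\to\infty$. So $S$ is thin.

In general, restrict $p_3$ to a bounded part of one of the sets in Assumption \ref{A2}(a). For fixed $i$, \eqref{cell} confines $K=k+p_3$ to a set of measure at most $C\Lambda^d|M_i|$. The function $E_K(k)=\tau(k)+\omega_3(K-k)$ has gradient $-n$ at $k$, so $|E_K(k)-E_K(k_i)|\le CL^{-3/2}$. The corresponding part of \eqref{KE} therefore has outer measure at most $C\Lambda^dL^{-3/2}$. For $d=3$ and $\mu>1$ we have $\Lambda=o(L^{1/2})$, and this bound tends to zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:thr}]
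Each $h(k)$ has countably many eigenvalues. In the convex and analytic cases, each $h_0(k)$ has countably many critical values. By Lemma \ref{L:noncrit} and \eqref{count}, the non-critical values $e$ contribute a countable set to $\Th(K)$ for almost every $K$. This proves case (iv). Lemma \ref{L:crit} and \eqref{count} give case (i). Lemma \ref{L:crit} and Fubini's theorem give the last assertion.

\emph{Case} (ii). For $k\ne0$, all vectors in $\Vel_a(k,e)$ are parallel to $k$. For critical points this holds because $v_j(p)$ is parallel to $p$. For eigenvectors, apply \eqref{FH} to rotations of $(k,u)$.

Fix a unit vector $\hat k$ and let $k=s\hat k$. Outside a countable set of $s$, the critical values are given by countably many smooth functions $\tau_n(s)$, and the corresponding velocities are $\tau_n'(s)\hat k$. This is clear for convex systems. For analytic systems, stratify the set of critical points $(s,q)$ into manifolds on which $s$ is constant or $ds\ne0$, and note that $de=(v_2\cdot\hat k)\,ds$ on each of them. Two functions $\tau_n$ meet with different derivatives only at countably many $s$.

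There are also only countably many $s$ with an eigenvector $u$ at the energy $\tau_n(s)$ for which $v(u)\ne\tau_n'(s)\hat k$. Otherwise separability would give a sequence of such pairs $(s,u)$, with distinct $s$, converging to another such pair. This contradicts \eqref{FH}. So the pairs $(k,v)$ that come from critical values lie in countably many smooth graphs, countably many sets $\{|k|=s,\ v\parallel k\}$, and $\{k=0\}$. Their union is thin, and \eqref{count} applies.

\emph{Case} (iii). We use two facts. The structure $\R_{\rm an,exp}$ is o-minimal \cite{DM}. If $F(z,q)$ is globally subanalytic, then the set of $z$ for which $F(z,\cdot)$ is integrable, and the function $\int F(z,q)\,dq$ on that set, are definable in this structure \cite{CLR}.

If $h_0(k)\equiv e$, then every $q$ is critical and the critical points generate $\Vel_a(k,e)$. Otherwise an eigenvector is determined by the finite-dimensional parameter $g=V_au$, through $\hat u=-\hat g/(h_0(k)-e)$. The conditions $u\in L^2$, $\|u\|=1$ and $V_au=g$ are definable in $(k,e,g)$, and so is $v(u)$. In both cases $\Vel_a(k,e)$ is the convex hull of a compact set. By Carath\'eodory's theorem, $\Th(K)$ is definable.

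Suppose that $\Th(K)$ is infinite. Then it contains an interval. By definable choice, on a subinterval we can choose $k$, $e$ and the $d+1$ critical points or parameters $g$ that represent $v_3(K-k)$ as $C^1$ functions of $E$. For each chosen critical point, the chain rule gives $e'=v\cdot k'$, where $v$ is its velocity. By separability there are $E_n\to E$, $E_n\ne E$, along which all chosen eigenvectors converge to their values at $E$. So \eqref{FH} gives the same relation for them at $E$. Taking the convex combination yields $e'=v_3(K-k)\cdot k'$. But differentiating $E=e+\omega_3(K-k)$ gives $e'-v_3\cdot k'=1$. Hence $\Th(K)$ is finite.

The same argument without eigenvectors shows that $\Th_0(K)$ is locally finite for every analytic system. For a convex system, $\Th_0(K)=\{\min\omega\}$.
\end{proof}

\section{Existence of channel wave operators}
Fix $K$, $E\notin\Th(K)$, and $\Delta$ as in Lemma \ref{L:M}. The following lemma is our main dynamical estimate. It says that a pair which has just interacted, far from the third particle, does not interact with that particle in one of the two time directions.

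\begin{lemma}\label{L:main}
There are $\epsilon,\rho,c_0>0$ with the following property. Let $a$, $O$, $\xi$ be as in Lemma \ref{L:M}. Fix $f\in C_c^\infty(\Delta)$, $\chi\in C_c^\infty(O)$ and $\beta\in C_c^\infty(\omega^{-1}(\Delta))$. Let $|y_0|=R$, and let $u_0$ be supported in the ball of radius $\epsilon R$ about $(0,y_0)$, with $\|u_0\|\le1$. Let $u$ be one of the following:
\begin{itemize}
\item[\textup{(I)}] $u=u_0$, where $|x^a|\le CR^\rho$ on $\supp u_0$ \textup{(a close pair)};
\item[\textup{(II)}] $u=\beta(p)u_0$, where $|v^a|\le\epsilon$ on $\supp\beta$ \textup{(a slow pair)};
\item[\textup{(III)}] $u=(e^{-i\sigma H_a}-e^{-i\sigma H_0})\beta(p)u_0$, where $|\sigma|\le\epsilon R$ \textup{(a scattered wave)}.
\end{itemize}
Put $\phi=f(H_a)\chi(k)u$. If $\pm\xi\cdot y_0\ge0$, then, uniformly for $\pm t\ge0$,
\[
e^{-itH}\phi\approx e^{-itH_a}\phi,\qquad\one(|x|\le c_0R)\,e^{-itH_a}\phi\approx0 .
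\]
\end{lemma}
The proof is given in Section \ref{S:main}.

\begin{proof}[Proof of Proposition \ref{P:ex}]
The free channel was treated in Lemma \ref{L:two}. For the others it suffices to consider $\phi=f(H_a)\chi(k)u$ with $u=P_au$. Put $\phi(t)=e^{-itH_a}\phi$. This vector stays uniformly localized in $x^a$, and $\one(|x|\ge Ct)\phi(t)\to0$ by finite speed. Lemma \ref{L:min}(a) with $T=t$ gives $\one(A\le t/2)\phi(t)\to0$. By Lemma \ref{L:min}(b), $\phi(t)$ is therefore supported, up to $o(1)$, in
\[
\{|x^a|\le t^\rho,\ \ \xi\cdot y\ge t/4,\ \ |y|\le Ct\}.
\]
So $\phi(t)=\tilde f(H_a)\tilde\chi(k)\phi(t)$ is, up to $o(1)$, a sum of boundedly many vectors of type (I), with $R$ comparable to $t$ and $\xi\cdot y_0\ge0$. Lemma \ref{L:main} gives $\sup_{s\ge0}\|(e^{-isH}-e^{-isH_a})\phi(t)\|\to0$. This is the Cauchy criterion for $\Omega_a\phi$.
\end{proof}

Together with Lemma \ref{L:two}(a), this shows that $\lim_{t\to\infty}e^{itH}e^{-itH_a}\phi$ exists for all $\phi\in\Ran\one_\Delta(H_a)$ and is annihilated by $\Pi$. Consequently, in Lemma \ref{L:main},
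\begin{equation}\label{Pi}
\Pi\phi\approx0\qquad\text{if }\xi\cdot y_0\ge0.
\end{equation}

\section{Proof of Proposition \ref{P:comp} and forward/backward waves}
\subsection{Forward/backward waves}
Let $R$ run through the powers of $2$. We consider uniformly bounded families of operators $U=(U_R)$.

\begin{definition}
Suppose that $\one_\Delta(H)U\approx U$ and that $\one(|x|\ge CR)U\approx0$ for some $C$. The family $U$ is \emph{backward} if
\begin{equation}\label{away}
\one(|x|\le cR)\,e^{-itH}U\approx0
\end{equation}
for some $c>0$, uniformly in $t\le0$. It is \emph{forward} if \eqref{away} holds uniformly in $t\ge0$ and, in addition, $\Pi U\approx0$. We write $\mathcal G$ for the set of sums of a forward and a backward family.
\end{definition}
The set $\mathcal G$ is a vector space. It is closed under $\approx$ and under right multiplication by bounded families. By Lemmas \ref{L:loc} and \ref{L:main}, \eqref{Pi}, and a partition of unity in $k$, the maps $u_0\mapsto f(H_a)u$ of types (I)--(III) belong to $\mathcal G$ whenever $|y_0|$ is comparable to $R$. For types (I) and (II) we may replace $f(H_a)$ by $f(H)$.

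\begin{lemma}\label{L:tr}
Let $|\sigma|\le CR$, and suppose that \eqref{away} holds uniformly for $t$ between $0$ and $\sigma$. If $e^{-i\sigma H}U\in\mathcal G$, then $U\in\mathcal G$.
\end{lemma}
\begin{proof}
Write $e^{-i\sigma H}U=U^++U^-$, with $U^+$ forward and $U^-$ backward. Let $\sigma>0$. By finite speed, both families $e^{i\sigma H}U^\pm$ are localized in $|x|\le CR$. Clearly $e^{i\sigma H}U^-$ is backward. The family $e^{i\sigma H}U^+$ satisfies \eqref{away} for $t\ge\sigma$. It does so also for $0\le t\le\sigma$, because it equals $U-e^{i\sigma H}U^-$. Since $\Pi$ commutes with $H$, it is forward. The case $\sigma<0$ is symmetric.
\end{proof}

\begin{lemma}\label{L:dec}
Let $f\in C_c^\infty(\Delta)$ and $\one_R=\one(R\le|x|<2R)$. Then $f(H)\one_R\in\mathcal G$.
\end{lemma}
\begin{proof}
Write
\[
f(H)\one_R=f(H)\big(\tilde f(H)-\tilde f(H_0)\big)\one_R+f(H)\tilde f(H_0)\one_R .
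\]
By Lemma \ref{L:loc}, the range of $(\tilde f(H)-\tilde f(H_0))\one_R$ is supported, up to $\approx0$, where $R/2\le|x|\le3R$ and $\min_a|x^a|\le R^\rho$. So the first term is a finite sum of terms of type (I).

The second term is a finite sum of terms $f(H)\beta(p)\one_Y$, where $\supp\beta\subset\omega^{-1}(\Delta)$ and $Y/R$ have small diameter. Fix $\epsilon_1>0$, small compared with $\epsilon$ and with $\epsilon\min_{\omega^{-1}(\overline\Delta)}|\nabla\omega|$. We arrange that on $\supp\beta$ either $|v^b|\ge\epsilon_1$ for all pairs $b$, or $|v^a|\le2\epsilon_1$ for one pair $a$. We also arrange that $|x+t\nabla\omega(p)|\ge R/2$ on $Y\times\supp\beta$, either for all $t\ge0$ or for all $t\le0$. We treat $t\ge0$; the other case is symmetric. Put $U(t)=e^{-itH_0}\beta(p)\one_Y$.

\emph{Late times.} If the constant $L$ is large, then $f(H)U(LR)\in\mathcal G$. Indeed, suppose first that all $|v^b|\ge\epsilon_1$. By \eqref{NS}, $U(t)$ is localized where all $|x^b|\ge\epsilon_1t/2$ for $t\ge LR$. Cook's method gives $e^{-isH}U(LR)\approx U(LR+s)$ uniformly in $s\ge0$, so $f(H)U(LR)$ is forward. Suppose next that $|v^a|\le2\epsilon_1$. Then $U(LR)=\tilde\beta(p)U(LR)$ is localized where $|x^a|\le3\epsilon_1LR$ and $|x|\ge\frac12LR\min|\nabla\omega|$. It is thus a finite sum of terms of type (II).

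\emph{One time step.} Let $0\le t\le LR$ and $\sigma=\epsilon_2R$, where $\epsilon_2$ is small compared with $\epsilon/c_*$. By \eqref{NS}, $U(t)\approx\sum_{Y'}U'$ with $U'=\tilde\beta(p)\one_{Y'}U(t)$. Here the sum runs over boundedly many sets $Y'\subset\{R/4\le|x|\le CR\}$ of diameter at most $\epsilon_2R$. If $Y'$ is at distance at least $2c_*\sigma$ from all three planes $\{x^b=0\}$, then finite speed and Duhamel's formula give $e^{-i\sigma H}U'\approx e^{-i\sigma H_0}U'$. Otherwise $Y'$ is close to one plane $\{x^a=0\}$ and at distance at least $cR$ from the other two. The same argument and Lemma \ref{L:loc}(c) then give
\[
f(H)(e^{-i\sigma H}-e^{-i\sigma H_0})U'\approx f(H_a)(e^{-i\sigma H_a}-e^{-i\sigma H_0})U',
\]
which is of type (III). Summing over $Y'$, we find
\[
e^{-i\sigma H}f(H)U(t)-f(H)U(t+\sigma)\in\mathcal G .
\]
By finite speed, $f(H)U(t)$ satisfies \eqref{away} for times between $0$ and $\sigma$. So, by Lemma \ref{L:tr}, $f(H)U(t+\sigma)\in\mathcal G$ implies $f(H)U(t)\in\mathcal G$. Take $L/\epsilon_2$ to be an integer. After this fixed number of steps we obtain $f(H)U(0)\in\mathcal G$.
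\end{proof}

\subsection{Proof of Proposition \ref{P:comp}}
It suffices to consider unit vectors $\psi=\Pi\psi=f(H)\psi$ with $f\in C_c^\infty(\Delta)$. By Lemma \ref{L:dec}, $f(H)\one_R=U_R^++U_R^-$ with $U^+$ forward and $U^-$ backward. Let $R_0$ be a power of $2$, and let $\varphi$ be a unit vector with bounded support in $\{|x|\ge R_0\}$. Put
\[
\varphi_-=\sum_{R\ge R_0}U_R^-\one_R\varphi .
\]
Up to $O(R^{-\kappa})$, the terms of this sum are supported in the shells $cR\le|x|\le CR$, which have bounded overlap. Hence $\|\varphi_-\|\le C$. For $t\ge0$ we also have $\|\one(|x|\le cR_0)e^{itH}\varphi_-\|\le CR_0^{-\kappa}$. Since $\|\Pi U_R^+\|\le CR^{-\kappa}$,
\[
|\la e^{-itH}\psi,\varphi\ra|\le CR_0^{-\kappa}+|\la\psi,e^{itH}\varphi_-\ra|\le CR_0^{-\kappa}+C\|\one(|x|\ge cR_0)\psi\| .
\]
Thus $\sup_{t\ge0}\|\one(|x|\ge R_0)e^{-itH}\psi\|\to0$ as $R_0\to\infty$. The operator $\one(|x|\le R_0)f(H)$ is compact. By Ruelle's theorem, $\psi$ lies in the pure point subspace. \qed

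\section{Proof of Lemma \ref{L:main}}\label{S:main}
\subsection{Outline of the proof}
We first show that the fast particles produced by a pair come from a small source (Lemma \ref{L:em}). We then show that a wave from such a source misses the third particle (Lemma \ref{L:dif}). Finally we cut $e^{-itH_a}\phi$ off to a narrow cone around $\{x^a=0\}$ and apply these two facts to whatever leaves the cone.

Fix $a$ and a compact subset $\mathcal K$ of $\{v^a\ne0\}$. Let $\gamma$ be an exponent in Assumption \ref{A2}(b) that works for both particles of the pair. Choose
\begin{equation}\label{par}
0<\eta<\eta_0<\tfrac12,\qquad\eta<1-\tfrac1\mu,\qquad0<\rho<\tfrac12,\qquad(d-1)\rho<\gamma\eta .
\end{equation}
In case (c) of Assumption \ref{A3} we also require $\rho>1/(2\mu-1)$. The condition on $\mu$ makes this possible when $\eta$ is close to $1/2$. For large $T$ put
\[
r=T^\rho,\qquad\theta=T^{-\eta},\qquad\theta_0=T^{-\eta_0}.
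\]
Let $Q$ be a fast multiplier supported in $\mathcal K$. An \emph{emitted wave} is a vector
\begin{equation}\label{em}
g=\int_0^{CT}e^{-isH_0}QF(s)\,ds,\qquad\supp F(s)\subset\{|x^a|\le Cr\},\qquad\int\|F(s)\|^2ds\le C/r .
\end{equation}
By the dual of the first bound in \eqref{smooth}, $\|g\|\le C$.

\subsection{The size of the source}
\begin{lemma}\label{L:em}
Let $\|\phi\|\le1$ and $0\le t\le2T$. Up to $\approx0$, the vector $Q(e^{-itH_a}-e^{-itH_0})\phi$ is an emitted wave. So is $Qe^{-itH_0}\phi$ if $\phi$ is supported in $\{|x^a|\le Cr\}$.
\end{lemma}
\begin{proof}
For the second claim write
\[
Qe^{-itH_0}\phi=r^{-1}\int_0^re^{-i(t+s)H_0}Q\,\big(e^{isH_0}\tilde Q\phi\big)\,ds
\]
and use \eqref{NS}.

Let $\vartheta_r=\vartheta(x^a/r)$ be a cutoff that vanishes for $|x^a|\le r$ and equals $1$ for $|x^a|\ge2r$. Put $\phi(s)=e^{-isH_a}\phi$. The second claim applies to $(1-\vartheta_r)\phi(t)$ and to $(1-\vartheta_r)\phi$. It therefore remains to treat
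\begin{equation}\label{duh}
Q\vartheta_r\phi(t)-e^{-itH_0}Q\vartheta_r\phi=-i\int_0^te^{-i(t-s)H_0}Q\big([\vartheta_r,H_0]+\vartheta_rV_a\big)\phi(s)\,ds .
\end{equation}
For fast $Q'$ define, with norms in $L^2$ over $s\in[0,2T]$,
\[
N(Q',r)=\|W_r\one(|x^a|\ge r)Q'\phi(s)\|,\qquad M(Q',r)=\|W_r^{-1}Q'\vartheta_rV_a\phi(s)\| .
\]
We shall show, after a preliminary reduction in case (a), that
\begin{equation}\label{flux}
N(Q',r)\le C,\qquad M(Q',r)\approx0
\end{equation}
for every fast $Q'$, and also when $r$ is replaced by a fixed multiple of $r$.

This suffices. By \eqref{smooth}, the potential term in \eqref{duh} is bounded by $CM(\tilde Q,r)$. Up to $O(r^{-\infty})$, the operator $Q[\vartheta_r,H_0]$ has the form $Q\one_XB\one_X\tilde Q$, where $X=\{r/2\le|x^a|\le3r\}$ and $\|B\|\le C/r$. So the commutator term has the form \eqref{em}, with $\|F\|_{L^2}\le Cr^{-1/2}N(\tilde Q,r/2)$.

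We first prove that
\begin{equation}\label{NM}
N(Q',r)\le C+CM(\tilde Q',r/8).
\end{equation}
We may assume that, on $\supp Q'$, the velocity $v^a$ makes a small angle with a fixed unit vector $\nu$. On the half-space $x^a\cdot\nu\le0$ use
\[
Q'\phi(s)=e^{-isH_0}Q'\phi-i\int_0^se^{-i(s-s')H_0}Q'V_a\phi(s')\,ds' .
\]
The part $(1-\vartheta_{r/8})V_a\phi$ of the source lies in $|x^a|\le r/4$. By \eqref{NS}, it contributes $O(r^{-\infty})$ on $\{|x^a|\ge r,\ x^a\cdot\nu\le0\}$. The other terms are bounded by \eqref{smooth}. On the opposite half-space use Duhamel's formula from the time $2T$. This proves \eqref{NM}. We now distinguish the cases of Assumption \ref{A3}.

\emph{Case} (c). Directly, $M(Q',r)\le Cr^{1/2-\mu}T^{1/2}\approx0$. Then \eqref{NM} gives \eqref{flux}.

\emph{Case} (b). We have $W_r^{-2}|\vartheta_rV_a|\le Cr^{1-\mu}$. The smoothness of $V_a$ gives $W_r^{-1}Q'\vartheta_rV_a(1-\tilde Q')=O(r^{-\infty})$. Hence
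\[
M(Q',r)\le Cr^{1-\mu}N(\tilde Q',r)+O(r^{-\infty}).
\]
Alternate this with \eqref{NM}. Each round gains a factor $T^{-\rho(\mu-1)}$. After a fixed number of rounds, the trivial bound $N\le CT^{1/2}$ gives \eqref{flux}.

\emph{Case} (a). We may assume that $Q$ has small support. By convexity, an energy surface of $h_0(k)$ that contains a non-critical point contains no critical point. So there are cutoffs $f_1,\chi_1$ such that $f_1(H_0)\chi_1(k)=1$ near $\supp Q$ and $Q_1=\tilde f_1(H_0)\tilde\chi_1(k)$ is fast. By Lemma \ref{L:loc}, replacing $\phi$ by $f_1(H_a)\chi_1(k)\phi$ changes the left side of \eqref{duh} by $O(1/r)$. After this replacement, $\phi(s)=\tilde f_1(H_a)\tilde\chi_1(k)\phi(s)$.

By Lemma \ref{L:loc}(a) and (c), the blocks of $\one(|x^a|\ge r)\big(\tilde f_1(H_a)\tilde\chi_1(k)-Q_1\big)$ at distance $D$ are $O(r^{-1/2}\la D\ra^{-\infty})$. Define $N(1,r)$ as above with $Q'=1$. Schur's test gives the first of the bounds
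\[
N(1,r)\le N(Q_1,r)+Cr^{-1/2}N(1,r/8)+O(r^{-\infty}),\qquad M(Q',r)\le Cr^{1-\mu}N(1,r),
\]
and the second is immediate. With \eqref{NM} we obtain
\[
N(1,r)\le C+C(r^{1-\mu}+r^{-1/2})N(1,r/8).
\]
Iterating as in case (b) gives $N(1,r)\le C$, and hence \eqref{flux}.
\end{proof}

\subsection{Diffraction}
We use symbols $\mathsf s(x,p)$ that are supported where $|x|\le CT$ and $|p|\le C$, and that satisfy
\[
|\partial_x^\alpha\partial_p^{\alpha'}\mathsf s|\le C_{\alpha\alpha'}(\theta_0T)^{-|\alpha|}\theta_0^{-|\alpha'|}.
\]
This is the semiclassical class $S_{\eta_0}$ with Planck constant $1/T$; see \cite[Chapter 4]{Zw}. On the lattice we regard $x/T$ as the semiclassical derivative on the momentum torus. A vector $g$ is \emph{carried} by a set $\Sigma$ if $g=\operatorname{Op}(\mathsf s)g+O(T^{-\infty})$, where $\mathsf s$ is supported within distance $C\theta_0$ of $\Sigma$ in the metric $|dx|/T+|dp|$. Since $\eta_0<1/2$, the usual rules hold. The free group moves a carrier along the free flow for times $O(T)$. An operator of the class restricts a carrier to the support of its symbol. A superposition of polynomially bounded total norm is carried by the union of the carriers.

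A vector of bounded norm is \emph{escaping} if it is carried by a set on which
\begin{equation}\label{esc}
|x^b+tv^b(p)|\ge c\,\theta\,(T+t)\qquad\text{for all }t\ge0\text{ and all three pairs }b.
\end{equation}
Since $\theta_0/\theta\to0$, this condition persists on $C\theta_0$-neighborhoods. Non-stationary phase then gives $\|V_be^{-itH_0}\operatorname{Op}(\mathsf s)\|\le C(\theta(T+t))^{-\mu}$. By Cook's method and \eqref{par}, every escaping $g$ satisfies
\begin{equation}\label{cook}
\sup_{t\ge0}\|(e^{-itH}-e^{-itH_a})g\|\le C\theta^{-\mu}T^{1-\mu}\approx0 .
\end{equation}

\begin{lemma}\label{L:dif}
Let $g$ be an emitted wave. Let $\zeta\in C_c^\infty(\R^{2d})$, with $|x^b|\ge c_1>0$ on $\supp\zeta$ for all three pairs. Then $\zeta(x/T)g$ is escaping, up to $\approx0$.
\end{lemma}
\begin{proof}
By \eqref{NS} we may assume that $F$ is supported in $|y|\le CT$. Divide this region into cubes $\Gamma$ of side $\theta_0T$, with centers $y_\Gamma$. Put $F_\Gamma=\one_\Gamma(y)F$. If $|y_\Gamma|\le c_1T/4$, let $\beta_\Gamma=0$. Otherwise let $\beta_\Gamma(p)$ be a cutoff, smooth at scale $\theta$, that equals $1$ where
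\[
\min_{b\ne a}\dist(v^b(p),\R y_\Gamma)\le\theta
\]
and vanishes where this minimum exceeds $2\theta$. The part of $g$ that is aimed at the third particle is $\sum_\Gamma g_\Gamma$, where
\[
g_\Gamma=\int e^{-isH_0}\beta_\Gamma QF_\Gamma(s)\,ds .
\]

\emph{The aimed part is small.} Let $\hat F_\Gamma(\lambda,q,k)$ be the Fourier transform of $F_\Gamma$ in $(s,x^a,y)$. Since $|x^a|\le Cr$ on the support of $F$, we have $\sup_q|\hat F_\Gamma|^2\le Cr^d\int|\hat F_\Gamma|^2dq$. For fixed $k$ the velocity $v_3$ is constant. On $\supp\beta_\Gamma$, either $v_1$ or $v_2$ lies within $2\theta$ of the line $v_3+\R y_\Gamma$. The coarea formula and Assumption \ref{A2}(b) give
\[
\|g_\Gamma\|^2=c\iint|\beta_\Gamma Q|^2\,|\hat F_\Gamma(\omega(q,k),q,k)|^2\,dq\,dk\le Cr^d\theta^\gamma\int\|F_\Gamma(s)\|^2ds .
\]
If $\Gamma$ and $\Gamma'$ are not adjacent, then $\la g_\Gamma,g_{\Gamma'}\ra=O(T^{-\infty})$ by \eqref{NS}. Indeed, the two sources differ by $O(r)$ in $x^a$ and by at least $\theta_0T\gg r$ in $y$, whereas $|v^a|\ge c$ and $|\nabla\omega|\le C$ on $\supp Q$. By \eqref{em} and \eqref{par},
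\[
\Big\|\sum_\Gamma g_\Gamma\Big\|^2\le Cr^{d-1}\theta^\gamma\approx0 .
\]

\emph{The rest escapes.} The vector $\zeta(x/T)(g-\sum g_\Gamma)$ is carried by points $(x,p)$ of the form $x=(0,y_\Gamma)+s\nabla\omega(p)$. Here $0\le s\le CT$, $p\in\supp(1-\beta_\Gamma)Q$, and all $|x^b|\ge3c_1T/4$. We check \eqref{esc}. For the pair $a$,
\[
|x^a+tv^a|=|x^a|+t|v^a|\ge c(T+t).
\]
For $b=(13)$ or $(23)$ we have $x^b+tv^b=y_\Gamma+(s+t)v^b$. If $|y_\Gamma|\le c_1T/4$, then $s|v^b|\ge c_1T/2$, and so
\[
|x^b+tv^b|\ge(s+t)|v^b|-c_1T/4\ge c(T+t).
\]
Otherwise $\dist(v^b,\R y_\Gamma)\ge\theta$, and so
\[
|x^b+tv^b|\ge\max\{\theta(s+t),\ c_1T/4-C(s+t)\}\ge c\,\theta\,(T+t).\qedhere
\]
\end{proof}

\subsection{Proof of Lemma \ref{L:main}}
We treat $\xi\cdot y_0\ge0$ and $t\ge0$. The other case follows by reversing the signs of $t$ and $A$ throughout. Put $\phi(t)=e^{-itH_a}\phi$ and $T=R+t$. In this proof, $\approx$ refers to $T$. By Lemma \ref{L:loc}, there is $C_1$, independent of $\epsilon$, such that
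\begin{equation}\label{init}
\|\one(|x-(0,y_0)|\ge C_1\epsilon T)\,\phi\|=O(T^{-\infty}).
\end{equation}

\emph{Step 1: the system expands.} There are $c_0<1/4$ and $C_0>2$, independent of small $\epsilon$, such that
\begin{equation}\label{exp}
\one(|x|\le2c_0T)\phi(t)\approx0,\qquad\one(|x|\ge C_0T)\phi(t)\approx0 .
\end{equation}
The second bound follows from finite speed, and so does the first if $t\le R/(4c_*)$. For larger $t$ we have $t\ge c_2T$. Take $\Theta$ as in Lemma \ref{L:min}(a), equal to $1$ on $(-\infty,-c_2/2]$ and to $0$ on $[-c_2/4,\infty)$. On the ball of radius $2C_1\epsilon T$ about $(0,y_0)$, the symbol of $A/T$ is at least $-C\epsilon$. So $\Theta(A/T)\phi\approx0$ for small $\epsilon$, by \eqref{init} and Lemma \ref{L:min}(b). Lemma \ref{L:min}(a) now gives $\one(A\le c_2T/2)\phi(t)\approx0$. Another application of Lemma \ref{L:min}(b) proves \eqref{exp}. This contains the second assertion of the lemma.

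Put $\delta=c_0/10$. Choose the parameters \eqref{par} for $\mathcal K=\omega^{-1}(\overline\Delta)\cap\{|v^a|\ge\delta/16\}$. Take $\epsilon$ small compared with $\delta/(C_1+c_*)$. There are finitely many $a$ and $O$, so one choice serves for all of them.

\emph{Step 2: what leaves the cone escapes.} Let $\zeta\in C_c^\infty(\R^{2d})$ be supported where all three $|x^b|\ge\delta/2$, and write $\zeta=\zeta(x/T)$. We claim that $\zeta\phi(t)$ is escaping, up to $\approx0$.

By Lemma \ref{L:loc}(c), $\zeta\phi(t)\approx\zeta\tilde f(H_0)\phi(t)$. Let $S(p)$ be a cutoff that equals $1$ for $|v^a|\le\delta/16$ and vanishes for $|v^a|\ge\delta/8$. By \eqref{NS}, the range of $e^{isH_0}S\tilde f(H_0)\zeta$ stays in $|x^a|\ge\delta T/4$ for $0\le s\le t$. Cook's method and \eqref{init} give
\[
\zeta\tilde f(H_0)S\phi(t)=\zeta\tilde f(H_0)Se^{-itH_0}\phi+O(T^{1-\mu})\approx0 .
\]
Using Lemma \ref{L:loc} again, we obtain
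\[
\zeta\phi(t)\approx\zeta Qe^{-itH_a}u,\qquad Q=(1-S)f(H_0)\chi(k).
\]
In case (I), $Qe^{-itH_a}u$ is an emitted wave, up to $\approx0$, by the two parts of Lemma \ref{L:em}. In case (II) the same holds because $Qe^{-itH_0}u=0$. In case (III) with $t+\sigma\ge0$, it follows from Lemma \ref{L:em} and the identity
\[
e^{-itH_a}u=\big(e^{-i(t+\sigma)H_a}-e^{-i(t+\sigma)H_0}\big)\beta u_0-\big(e^{-itH_a}-e^{-itH_0}\big)e^{-i\sigma H_0}\beta u_0 .
\]
In these cases Lemma \ref{L:dif} proves the claim. If $t+\sigma<0$, then $t\le\epsilon R$, and $\zeta\phi(t)\approx0$ by finite speed.

\emph{Step 3: comparison of the two dynamics.} Let $j=j_1j_2$. Here $j_1(x^a)$ equals $1$ for $|x^a|\le\delta$ and vanishes for $|x^a|\ge2\delta$. The function $j_2(x)$ equals $1$ for $2c_0\le|x|\le C_0$ and is supported in $c_0\le|x|\le2C_0$. Put $J(t)=j(x/T)$. On $\supp j$ we have $|x^b|\ge c_0/2$ for $b\ne a$, so $\|(H-H_a)J(t)\|\le CT^{-\mu}$. By Assumption \ref{A1} and Taylor's formula,
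\[
z(t):=(\partial_tJ+i[H_0,J])\phi(t)=T^{-1}(\nabla j)(x/T)\cdot\big(\nabla\omega(p)-x/T\big)\tilde f(H_a)\phi(t)+O(T^{-2}).
\]
The term containing $j_1\nabla j_2$ is $O(T^{-1-\kappa})$. To see this, commute that function to the right, using Lemma \ref{L:loc}(a), and apply \eqref{exp}. In the term containing $j_2\nabla j_1$, Lemma \ref{L:loc} allows us to replace $\tilde f(H_a)$ by $\tilde f(H_0)\zeta$, where $\zeta$ is as in Step 2 and equals $1$ near $\supp(j_2\nabla j_1)$. Hence $Tz(t)$ is escaping, up to $\approx0$. By \eqref{cook},
\[
\sup_{s\ge0}\|(e^{-isH}-e^{-isH_a})z(t)\|\le C(R+t)^{-1-\kappa}.
\]
Now write Duhamel's formula for $J(t)\phi(t)$ with respect to each of the two dynamics:
\begin{align*}
J(t)\phi(t)&=e^{-itH_a}J(0)\phi+\int_0^te^{-i(t-s)H_a}z(s)\,ds\\
&=e^{-itH}J(0)\phi+\int_0^te^{-i(t-s)H}\big(z(s)+i(H-H_a)J(s)\phi(s)\big)\,ds .
\end{align*}
By \eqref{init}, $J(0)\phi=\phi+O(R^{-\infty})$. Subtracting the two formulas gives
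\[
\sup_{t\ge0}\|(e^{-itH}-e^{-itH_a})\phi\|\le C\int_0^\infty\big((R+s)^{-1-\kappa}+(R+s)^{-\mu}\big)\,ds\le CR^{-\kappa'}
\]
for some $\kappa'>0$. This proves Lemma \ref{L:main} and completes the proof of Theorem \ref{Thm}. \qed

\end{document}
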